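\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Extinction of the Mean Field]{Exponential Extinction of the Mean Field for Classical Waves in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35R60; Secondary 78A48, 35Q61, 82B44}
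\keywords{Averaged Green Operator, Coherent Wave, Limiting Absorption, Maxwell Equations, Pluriharmonic Functions}

\begin{abstract}
We consider electromagnetic, acoustic and elastic waves in a lossless random medium that fills the whole space. The medium is built from bounded independent random variables with a smooth density. We prove that the averaged Green operator has infinitely differentiable boundary values at all non-zero real frequencies, and that these boundary values decay exponentially in space. As a consequence, the mean of every wave without a static component tends to zero in $L_2$ at large times, although the energy is conserved. The dimension, the frequency and the contrast are arbitrary, and localization is not assumed.
\end{abstract}
\maketitle

\section{Introduction}

Classical waves in a lossless medium obey systems of the form
\begin{equation}\label{wave}
iM(x)\,\partial_t u=Au,\qquad
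M=\begin{pmatrix}\varepsilon&0\\0&\mu\end{pmatrix},\quad
A=\begin{pmatrix}0&D^*\\ D&0\end{pmatrix},
\end{equation}
where $x\in\R^d$, $D$ is a first-order operator with constant coefficients, and $\varepsilon(x)$, $\mu(x)$ are positive-definite matrices. We take $\varepsilon$ to be random. The main examples are the following.

1. Maxwell's equations with random permittivity ($D=-i\curl$):
\[
\varepsilon\,\partial_tE=\curl H,\qquad \mu\,\partial_tH=-\curl E.
\]

2. Acoustic equations with the random coefficient in either position ($D=-i\nabla$ or $D=-i\dv$):
\[
\varepsilon\,\partial_t^2w=\dv(\mu^{-1}\nabla w),\qquad
\mu\,\partial_t^2w=\dv(\varepsilon^{-1}\nabla w).
\]

3. Linear elasticity with random density or random compliance, where the symmetric gradient takes the place of $\nabla$.

The expectation $\E u$ is called the mean field, or the coherent wave. It is determined by the averaged Green operator
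\[
\overline G(\omega)=\E\,(A-\omega M)^{-1},\qquad \Im\omega>0.
\]
The theory of multiple scattering developed by Foldy \cite{Fo}, Lax \cite{La} and Keller \cite{Ke} (see also \cite{Fr}) predicts that, for the mean field, disorder acts like absorption. That is, $\overline G(\omega)$ should have a limit on the real axis, and the kernel of the limit should decay exponentially, over a distance known as the extinction length. The prediction is obtained by truncating a formal series. The mathematical problem is to prove it for a fixed infinite medium at a fixed frequency.

To our knowledge, this problem has been open in dimensions $d\ge2$. The available results are of three kinds.

\textbf{(i)} \emph{Results with a small parameter.} Attenuation of the coherent wave has been derived in scaling limits for layered media \cite{FGPS}, for forward scattering \cite{BoG}, and for weakly disordered harmonic crystals on the kinetic time scale \cite{LS}. Homogenization describes long waves up to times that are powers of the wavelength \cite{BeG,DGR}. At zero frequency and small contrast, the averaged lattice Green function was analyzed by Bourgain \cite{Bo}, and the sharp, algebraic, decay of the associated kernel was found in \cite{BL}.

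\textbf{(ii)} \emph{Results from localization theory.} Classical waves are localized near the edges of spectral gaps \cite{FK}. At general frequencies one has spectral averaging \cite{CH} and Wegner estimates \cite{FK,DV}. These bound local quantities, but they give neither continuity of $\overline G$ up to the real axis nor spatial decay.

\textbf{(iii)} \emph{Results for Schr\"odinger operators.} The averaged resolvent is explicit when the potential has the Cauchy law \cite{Ll}; see \cite{FH} for laws with a Cauchy convolution factor. Regularity of the density of states is known at large disorder \cite{CFS} and in the localized regime \cite{DKM}. At weak disorder, Duerinckx and Shirley \cite{DS} proved decay on the kinetic time scale and stated resonance conjectures that would describe all times. The recent preprints \cite{OA} determine spectral types for the lattice Anderson model, in which each random variable is a perturbation of rank one.

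For \eqref{wave}, the Cauchy law is not available, because $\varepsilon$ has to be positive. Moreover, each random variable is a perturbation of infinite rank, and for Maxwell's equations it is not even relatively compact.

In this paper we solve the problem for media of the form $\varepsilon=\sum_kg_kU_k(x)$. Here the $U_k$ are measurable profiles that cover the space, and the $g_k$ are independent, with a smooth compactly supported density. The random checkerboard is an example. We show that $\overline G$ is smooth up to $\R\setminus\{0\}$ and that, for real $\omega\neq0$,
\begin{equation}\label{intro}
\big\|1_{B(x,1)}\,\partial_\omega^{\,l}\overline G(\omega+i0)\,1_{B(x',1)}\big\|\le C_l\,e^{-\gamma|x-x'|},\qquad l=0,1,\ldots
\end{equation}
It follows that the coherent wave dies out in time, and that all effective wave numbers stay away from the real axis. Our proof does not give the size of $\gamma$. It also does not cover two-phase composites, whose coefficients have no density.

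The starting point is Lloyd's observation \cite{Ll} that averaging over a Cauchy variable is the same as inserting an absorber. We prove that a small multiple of the Cauchy density can be subtracted from the density of every $g_k$ without destroying positivity: the resulting signed product measure still acts on Green functions as a probability measure would. The proof combines a boundary estimate for pluriharmonic functions with the induction that Dobrushin \cite{Do} introduced for polymer models (see also \cite{SS}). We also use the exponential weights of Combes and Thomas \cite{CT}.

The paper is organized as follows. Section \ref{s2} collects the analytic tools. Section \ref{s3} treats time-harmonic waves and contains the proof of \eqref{intro}. Section \ref{s4} deals with the evolution equation. Section \ref{s5} applies the results to polycrystals and to the effective medium. Two auxiliary lemmas are proved in the Appendix.

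\section{Absorbing Operators and Pluriharmonic Functions}\label{s2}

Let $D=-i\sum_{l=1}^dD_l\partial_l$, where the $D_l$ are constant $n_2\times n_1$ matrices. Then the operator $A$ in \eqref{wave} is a self-adjoint Fourier multiplier on $\mathcal H=L_2(\R^d;\C^{n_1}\oplus\C^{n_2})$. We denote the symbols by $D(\xi)$ and $A(\xi)$, and choose the unit of time so that $\|A(\xi)\|\le|\xi|$. Bounded Lipschitz functions $\varphi$ preserve the domains of $D$ and $D^*$, and $[A,\varphi]=-iA(\nabla\varphi)$.

Inner products are linear in the second argument, $\Im W=(W-W^*)/(2i)$, and $B(x,r)$ is an open ball. We write $\C_+$ for the open upper half-plane and $\one=(1,\ldots,1)$.

\begin{definition}
A bounded operator $W$ on $\mathcal H$ is \textbf{absorbing} if $\Im W$ is bounded below by a positive number. In that case $R(W)=(A-W)^{-1}$ exists and is bounded.

We say that $W$ \textbf{equals} a matrix function $w$ \textbf{on} a set $O$ if $1_OW=W1_O=w1_O$. An operator $T$ is \textbf{supported in} $O$ if $T=1_OT1_O$.
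\end{definition}

\begin{proposition}\label{ct}
Let $W$ be absorbing, and let $\Im W\ge\beta1_S$ for a measurable set $S$ and a number $\beta>0$. Then
\begin{enumerate}
\item $\|1_SR(W)1_S\|\le1/\beta$;
\item if $W$ is a multiplication operator and $\varphi$ is a bounded real Lipschitz function with $2|\nabla\varphi|\le\Im W$ almost everywhere, then
\[
\|1_Se^{\varphi}R(W)e^{-\varphi}1_S\|\le2/\beta .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
If $f=1_Sf$ and $\psi=R(W)f$, then
\[
\beta\|1_S\psi\|^2\le\langle\psi,(\Im W)\psi\rangle=\Im\langle f,\psi\rangle\le\|f\|\,\|1_S\psi\|.
\]
For the second statement, which is the estimate of \cite{CT}, note that $e^\varphi R(W)e^{-\varphi}=R(W-iA(\nabla\varphi))$ and $\Im (W-iA(\nabla\varphi))\ge\frac12\Im W$.
\end{proof}

Next, we describe averages of holomorphic functions by means of moments. Put
\[
q(v)=\frac{v-i}{v+i},\qquad \kappa(t)=\frac1{\pi(1+t^2)}.
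\]
The map $q$ sends $\C_+$ onto the unit disc, and it sends $\kappa\,dt$ to the uniform measure on the circle. For a complex sequence $m=(m_n)_{n\ge1}\in\ell_1$, define the real function
\[
p_m(t)=\Big(1+2\Re\sum_{n\ge1}m_n\overline{q(t)}^{\,n}\Big)\kappa(t),\qquad t\in\R .
\]
Then $\int p_m\,dt=1$ and $|p_m-p_{m'}|\le2\|m-m'\|_{\ell_1}\,\kappa$. If $F=\sum_{n\ge0}F_nq^n$ is bounded and holomorphic in $\C_+$ and continuous up to $\R$, then
\begin{equation}\label{pair}
\int F\,p_m\,dt=F_0+\sum_{n\ge1}m_nF_n .
\end{equation}
So this integral is holomorphic in $m$, although $p_m$ is real.

Suppose that $V$ is a random point of $\overline\C_+=\C_+\cup\R$ whose moments $m_n=\E\,q(V)^n$ are summable. Comparing Fourier coefficients, we see that $p_m\,dt$ is the average of the harmonic measure at $V$. Hence
\begin{equation}\label{sweep}
\E\,h(V)=\int h\,p_m\,dt
\end{equation}
for every bounded harmonic function $h$ that is continuous up to $\R$.

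For the rest of the paper we fix a probability density $\rho$ with the following property.

\smallskip
\textbf{(R)} \emph{$\rho\in C^\infty(\R)$ is positive on an interval $I=(a,b)$, $0<a<b<\infty$, and vanishes outside $I$.}
\smallskip

For $z\in\overline\C_+\setminus\{0\}$ and $y\ge0$, let
\begin{equation}\label{mom}
m_n(z,y)=\int q(zt+iy)^n\rho(t)\,dt,\qquad \rho_y=p_{m(1,y)} .
\end{equation}
By Lemma A.1 in the Appendix, $m(z,y)$ is a smooth $\ell_1$-valued function. Therefore $y\mapsto\rho_y/\kappa$ is a smooth map from $[0,1]$ to the space of continuous functions on $\R\cup\{\infty\}$, and $\rho_0=\rho$.

Let $\mathcal P_n$ be the class of bounded, continuous, non-negative functions on $\overline\C{}_+^{\,n}$ that are pluriharmonic in $\C_+^n$. Restricting a non-negative pluriharmonic function $h$ to a disc through the center of the polydisc, we get Harnack's inequality
\begin{equation}\label{harn}
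\frac{1-\sigma}{1+\sigma}\,h(i\one)\le h(v)\le\frac{1+\sigma}{1-\sigma}\,h(i\one),\qquad \sigma=\max_k|q(v_k)| .
\end{equation}
Recall that $1-|q(v)|^2=4\Im v/|v+i|^2$. By \eqref{sweep} and \eqref{harn}, there is a number $C_1\ge1$, \emph{independent of $n$}, such that for $0<\eta\le1$ and $h\in\mathcal P_n$,
\begin{equation}\label{C1}
|\rho_\eta-\rho|\le C_1\eta\,\kappa,\qquad
\int h\,\kappa^{\otimes n}=h(i\one)\le\frac{C_1}{\eta}\int h\,\rho_\eta^{\otimes n}.
\end{equation}

By \eqref{C1}, replacing one factor $\rho_\eta$ with $\rho$ changes $\int h\,\rho_\eta^{\otimes n}$ by at most a fixed multiple of itself. The next theorem shows that the multiple is small if $h$ depends weakly on that variable at points \emph{far from the real boundary}. Put
\[
\mathbb K=\{v\in\C:\ |v|\le b+2,\ \Im v\ge1/2\}.
\]

\begin{theorem}\label{key}
For every integer $N\ge1$ there is a number $C_N$, depending only on $N$ and $\rho$, with the following property. Given $n\ge1$ and $\delta\in(0,1/2)$, there is an $\eta_0(n,\delta)>0$ such that
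\begin{equation}\label{keyeq}
\Big|\int h\;(\rho-\rho_\eta)\otimes\rho_\eta^{\otimes(n-1)}\Big|
\le \frac{C_N\,n}{|\log\delta|^{N}}\int h\,\rho_\eta^{\otimes n}
\end{equation}
for all $\eta\in(0,\eta_0)$ and all $h\in\mathcal P_n$ that satisfy
\begin{equation}\label{S}
|h(v')-h(v)|\le4\delta\,h(v)
\end{equation}
whenever $v,v'\in\mathbb K^n$ differ only in the first coordinate.
\end{theorem}

\begin{proof}
In this proof $C$ and $c$ depend only on $\rho$. Put $\Theta=C_Nn|\log\delta|^{-N}$, with $C_N$ to be chosen. Suppose that \eqref{keyeq} fails for a sequence $\eta_l\to0$ and functions $h_l$. We normalize them by $h_l(i\one)=1$ and define
\[
Z_l=\int h_l\,\rho_{\eta_l}^{\otimes n},\qquad
J_l=\int h_l\;\frac{\rho_{\eta_l}-\rho}{\eta_l}\otimes\rho_{\eta_l}^{\otimes(n-1)} .
\]
Then $\eta_l|J_l|>\Theta Z_l\ge\Theta\eta_l/C_1$.

\emph{Step 1: passage to the limit.} Along a subsequence, the probability measures $h_l\kappa^{\otimes n}dt$ converge weakly on the torus $(\R\cup\{\infty\})^n$ to a measure $\nu$. The functions $h_l$ then converge, locally uniformly in $\C_+^n$, to the Poisson integral $h$ of $\nu$. The function $h$ is positive and pluriharmonic, it satisfies \eqref{S}, and $h(i\one)=1$. For $y\in(0,1]^n$,
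\begin{equation}\label{poi}
\int h(g+iy)\,\rho^{\otimes n}(g)\,dg=\int\bigotimes_{k=1}^n\frac{\rho_{y_k}}{\kappa}\,d\nu .
\end{equation}
Write $h=\Im\Phi$ with $\Phi$ holomorphic. Since $\rho_y/\kappa$ is smooth in $y$ in the uniform norm, $J_l$ converges to the derivative of the right-hand side of \eqref{poi} in $y_1$ at $y=0$. Thus
\begin{equation}\label{J}
J:=\lim_lJ_l=\lim_{y\downarrow0}\int\Re\,\partial_1\Phi(g+iy\one)\,\rho^{\otimes n}(g)\,dg,\qquad |J|\ge\Theta/C_1 .
\end{equation}

Also, $Z_l<\eta_l|J_l|/\Theta\to0$. So the right-hand side of \eqref{poi} vanishes at $y=0$, and $h(\cdot+iy)\to0$ in $L_{1,\rm loc}(I^n)$ as $y\to0$.

We now use the reflection form of the edge-of-the-wedge theorem \cite{Ru}. It states that if $\Phi$ is holomorphic in $\C_+^n$ and $\Im\Phi(\cdot+iy)\to0$ in the sense of distributions on an open set $E\subset\R^n$, then $\Phi$ extends holomorphically to an open set containing $\C_+^n\cup E\cup(-\C_+)^n$, with $\Phi(\bar v)=\overline{\Phi(v)}$. We apply it with $E=I^n$.

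\emph{Step 2: a pointwise bound.} For $t\in I$, let $s(t)=\min(1,t-a,b-t)$. Fix $g\in I^n$ and put
\[
s=\min_ks(g_k),\qquad \Gamma=\R\setminus(-s,s),\qquad w(\zeta)=\partial_1\Phi(g+\zeta\one).
\]
The functions $w(\zeta)$ and $\Phi(g+\zeta\one)$ are holomorphic in $\C\setminus\Gamma$ and real on $(-s,s)$. The Schwarz--Pick lemma in the first variable and the Nevanlinna representation in $\zeta$ give, for $\Im\zeta>0$,
\[
|w(\zeta)|\le\frac{h(g+\zeta\one)}{\Im\zeta}=\varpi_0+\int_\Gamma\frac{\varpi(dt)}{|t-\zeta|^2},
\]
with a number $\varpi_0\ge0$ and a positive measure $\varpi$. At $\zeta=i$ the right-hand side equals $h(g+i\one)$, which is at most $C$ by \eqref{harn}. By symmetry and continuity, it follows that
\[
|w(\zeta)|\le C\dist(\zeta,\Gamma)^{-2},\qquad |\zeta|\le3 .
\]
The disc $|\zeta-i|\le r_*:=(1+s^2/4)^{1/2}$ lies at distance at least $s^2/4$ from $\Gamma$. Hence $|w|\le Cs^{-4}$ on this disc.

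Now let $|\zeta-i|\le1/4$. The point $g+\zeta\one$ remains in $\mathbb K^n$ when its first coordinate is moved by at most $1/4$. By \eqref{S}, \eqref{harn} and the gradient estimate for harmonic functions, $|w(\zeta)|\le C\delta$.

We apply the three circles theorem with center $i$ and radii $1/4$, $1$, $r_*$. Since $\log r_*/\log(4r_*)\ge cs^2$, we obtain
\[
|w(iy)|\le Cs^{-4}\delta^{cs^2},\qquad 0\le y\le1 .
\]

\emph{Step 3: integration.} The number $s$ is one of the numbers $s(g_k)$. By (R), $\rho(t)\le C_N'\,s(t)^{2N+4}$ on $I$. Therefore \eqref{J} gives
\[
|J|\le Cn\int_Is(t)^{-4}\delta^{cs(t)^2}\rho(t)\,dt\le C_N''\,n\,|\log\delta|^{-N},
\]
where $C_N''$ depends only on $N$ and $\rho$. With $C_N=2C_1C_N''$, this contradicts $|J|\ge\Theta/C_1$.
\end{proof}

\section{Time-Harmonic Waves}\label{s3}

\subsection{The setting}

Consider a countable family of points $x_k\in\R^d$. We call the indices $k$ \emph{sites}. We make the following assumptions, with fixed numbers $N_0$ and $\lambda\in(0,1]$.

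\begin{enumerate}
\item[\textbf{M1}] Every unit ball contains $x_k$ for at most $N_0$ sites $k$. The $n_1\times n_1$ matrix functions $U_k$ are measurable, Hermitian and non-negative, and $U_k=0$ outside $B(x_k,1)$. The $n_2\times n_2$ matrix function $\mu$ is measurable and Hermitian. Moreover,
\[
\lambda\le\sum_kU_k(x)\le\lambda^{-1},\qquad \lambda\le\mu(x)\le\lambda^{-1}.
\]
\item[\textbf{M2}] $\varepsilon(x)=\sum_kg_kU_k(x)$, where the $g_k$ are independent random variables whose common density $\rho$ satisfies (R).
\end{enumerate}

We write $G(\omega)=(A-\omega M)^{-1}$, $\overline G=\E G$, and $1_x=1_{B(x,1)}$.

\begin{theorem}\label{main}
Assume \textbf{M1} and \textbf{M2}. Then $\overline G$ extends from $\C_+$ to a function on $\overline\C_+\setminus\{0\}$ that is infinitely differentiable in the operator norm of $\mathcal H$. For every compact set $\Omega\subset\overline\C_+\setminus\{0\}$ there are numbers $\gamma>0$ and $C_l$ such that
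\begin{equation}\label{maineq}
\|1_x\,\partial_\omega^{\,l}\overline G(\omega)\,1_{x'}\|\le C_l\,e^{-\gamma|x-x'|}
\end{equation}
for all $\omega\in\Omega$, $x,x'\in\R^d$ and $l\ge0$. The number $\gamma$ depends only on $d$, $N_0$, $\lambda$, $\rho$ and $\Omega$; the numbers $C_l$ depend, in addition, on $l$.
\end{theorem}

\begin{example}
Some randomness is necessary. If $M$ is the identity and $D\ne0$, then $\|G(\omega)\|=1/\Im\omega$, so $G$ has no bounded limit at any real frequency. The point $\omega=0$ must be excluded as well. For Maxwell's equations with $\mu=1$ and $f=(0,\nabla\phi)$, we have $G(\omega)f=-f/\omega$ for every $\varepsilon$.
\end{example}

For the proof we allow complex values of the random variables and add an auxiliary absorption $\alpha\in(0,1]$. No estimate will depend on $\alpha$. For a bounded family $v=(v_k)$ in $\overline\C_+$, let
\[
W(v)=\diag\Big(\sum_kv_kU_k,\ \mu\Big)+i\alpha .
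\]
We also write $U_k$ for $\diag(U_k,0)$.

\subsection{Shielding}

The imaginary parts of the $v_k$ damp only the first component of the field. The next lemma transfers part of this damping to the second component.

\begin{lemma}\label{rot}
Let $S\subset\R^d$ be measurable, $O=\{x:\dist(x,S)<1\}$, and $0<s\le1\le L$. Suppose that $|v_k|\le L$ and $\Im v_k\ge s$ whenever $B(x_k,1)$ meets $O$. Then there are unitary matrix functions $\Theta_1,\Theta_2$, equal to the identity outside $O$, and a bounded matrix function $P$, equal to zero outside $O$, with the following property. If $W$ is absorbing and equals $W(v)$ on $O$, then $W+P$ is absorbing and
\[
R(W)=\Theta_2R(W+P)\Theta_1,\qquad \Im(W+P)\ge\beta1_S,\qquad \beta=\frac{\lambda^3s}{64L}.
\]
In particular, $\|1_SR(W)1_S\|\le1/\beta$. The functions $\Theta_1,\Theta_2$ do not depend on $v$, and $P$ depends on $v$ only through the restriction of $W(v)$ to $O$.
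\end{lemma}

\begin{proof}
Let $\theta_0=\lambda^2s/(16L)$ and $\theta(x)=\theta_0(1-\dist(x,S))_+^2$, so that $|\nabla\theta|^2\le4\theta_0\theta$. Take $\Theta_1=\diag(e^{-i\theta},1)$ and $\Theta_2=\diag(1,e^{i\theta})$. Then $\Theta_1(A-W)\Theta_2=A-(W+P)$, where $P=0$ outside $O$, and $W+P$ equals
\[
\begin{pmatrix}e^{-i\theta}\big(\sum_kv_kU_k+i\alpha\big)&-D(\nabla\theta)^*\\[2pt]0&e^{i\theta}(\mu+i\alpha)\end{pmatrix}
\]
on $O$. The imaginary part of the first diagonal entry is at least $\frac34s\lambda-\theta_0L/\lambda\ge s\lambda/2$. That of the second is at least $(\lambda\theta+\alpha)/2$. On a vector $(u_1,u_2)$, the off-diagonal entry contributes at most
\[
|\nabla\theta||u_1||u_2|\le\frac{s\lambda}4|u_1|^2+\frac{4\theta_0\theta}{s\lambda}|u_2|^2\le\frac{s\lambda}4|u_1|^2+\frac{\lambda\theta}4|u_2|^2 .
\]
Hence $\Im(W+P)\ge\diag(s\lambda/4,\ \lambda\theta/4+\alpha/2)$ on $O$. It remains to note that $\theta=\theta_0$ on $S$ and to use Proposition \ref{ct}(1).
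\end{proof}

Let $r\ge10$ be a radius, to be chosen below. For a site $j$ and a set of sites $X$, define
\[
Q_j=B(x_j,r),\qquad j^+=\{k:|x_k-x_j|<r+1\},\qquad X^+=\bigcup_{j\in X}j^+ .
\]
Only the variables $v_k$ with $k\in j^+$ affect $W(v)$ on $Q_j$. We now show that, seen from outside an absorbing ball, a change at its center is equivalent to an exponentially small non-local perturbation.

\begin{lemma}\label{shield}
There are numbers $C,c>0$, depending only on $\lambda$ and $b$, such that the following holds with $\delta=Ce^{-cr}$. Let $v,v'\in\mathbb K^{j^+}$ differ only at $j$. Then there are bounded operators $P$ and $T$, supported in $Q_j$, such that for every absorbing $W$ that equals $W(v)$ on $Q_j$:
\begin{enumerate}
\item $W^\zeta=W+P-\zeta T$ is absorbing for all complex $\zeta$ with $|\zeta|\le1/\delta$;
\item for all $f,f'\in\mathcal H$ that vanish on $Q_j$,
\begin{align*}
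\langle f,R(W^0)f'\rangle&=\langle f,R(W)f'\rangle,\\
\langle f,R(W^1)f'\rangle&=\langle f,R(W+(v_j'-v_j)U_j)f'\rangle .
\end{align*}
\end{enumerate}
The operators $P$ and $T$ are the same for all such $W$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{rot}, with $S=B(x_j,r-1)$, $s=1/2$ and $L=b+2$, to both $W$ and $W+(v_j'-v_j)U_j$. The two resulting operators are $W+P$ and $W+P+P'$, where $P'=e^{-i\theta_0}(v_j'-v_j)U_j$. The transformation does not change matrix elements between $f$ and $f'$.

Let $W_*$ be the matrix function that equals $W+P+P'$ on $S$ and $i\beta$ elsewhere. It depends only on $v'$, and $\Im W_*\ge\beta$. Put
\[
\chi(x)=\min\big(1,(r-1-|x-x_j|)_+\big),\qquad T=[A,\chi]\,R(W_*)\,P' .
\]
The operator $T$ is supported in $S$. The supports of $\nabla\chi$ and $P'$ are at distance at least $r-3$, so Proposition \ref{ct}(2) gives
\[
\|T\|\le2\beta^{-1}e^{-\beta(r-3)/2}\|P'\| .
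\]
The operator $W^\zeta$ is absorbing as long as $|\zeta|\,\|T\|\le\beta/2$, which proves (1).

Since $\chi P'=P'$, we have $(A-W-P-P')\chi R(W_*)P'=P'+T$. Therefore
\[
(A-W-P-P')\big(1+\chi R(W_*)P'\big)=A-W^1,
\]
that is, $R(W+P+P')=(1+\chi R(W_*)P')R(W^1)$. Since $\chi f=0$, this proves (2).
\end{proof}

\subsection{Positivity Theorem}

Fix points $x,x'\in\R^d$ and unit vectors $f=1_xf$, $f'=1_{x'}f'$. Put
\[
F(W)=\langle f,R(W)f'\rangle,\qquad S=B(x,1)\cup B(x',1),\qquad O=B(x,2)\cup B(x',2).
\]
We sort the sites by the distance from $x_k$ to $\{x,x'\}$. The set $X_0$ consists of the sites at distance less than $3$, and $X_1$ of those at distance in $[3,r+4)$. All other sites are called \emph{far}. If $j$ is far, then $Q_j\cap O=\emptyset$ and $j^+\cap X_0=\emptyset$.

Only the sites in $X_0$ affect $W(v)$ on $O$. Fix values $v^0\in\C_+^{X_0}$ for them. Both $|v|$ and $1/\Im v$ are at most $4/(1-|q(v)|)$. So Lemma \ref{rot} gives
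\begin{equation}\label{K}
|F(W)|\le K:=C\prod_{k\in X_0}\big(1-|q(v^0_k)|\big)^{-2}
\end{equation}
for \emph{every} absorbing $W$ that equals $W(v^0)$ on $O$.

\begin{definition}
A triple $(W_0,Y,\Lambda)$ is \textbf{admissible} if
\begin{enumerate}
\item $Y$ is a finite set of sites disjoint from $X_0$, and $\Lambda$ is a set of far sites with $\Lambda^+\subset Y$;
\item $W_0$ is an absorbing operator that equals $W(v^0)$ on $O$ and equals $W(0)$ on $Q_j$ for every $j\in\Lambda$.
\end{enumerate}
\end{definition}

We allow non-local operators $W_0$ so that Lemma \ref{shield} can be used inside an induction. Three operations preserve admissibility:
\begin{itemize}
\item making $\Lambda$ smaller;
\item \emph{freezing} a variable $k\in Y\setminus\Lambda^+$, that is, removing $k$ from $Y$ and adding $v_kU_k$ to $W_0$, with $v_k\in\overline\C_+$;
\item adding to $W_0$ an operator supported in a set disjoint from $O$ and from all $Q_j$, $j\in\Lambda$, provided the sum is absorbing.
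\end{itemize}

For an admissible triple, \eqref{K} shows that the function
\[
h(v)=K-\Re F\Big(W_0+\sum_{k\in Y}v_kU_k\Big)
\]
belongs to $\mathcal P_{|Y|}$. Given $\eta>0$ and a real integrable function $p$, which may change sign, define
\[
Z_\Lambda=\int_{\R^Y}h(t)\prod_{k\in\Lambda}p(t_k)\prod_{k\in Y\setminus\Lambda}\rho_\eta(t_k)\,dt .
\]

Call the sites $k$ and $l$ \emph{adjacent} if $|x_k-x_l|<2r+2$; in particular, every site is adjacent to itself. If $k$ and $l$ are not adjacent, then $k^+\cap l^+=\emptyset$ and $Q_k\cap Q_l=\emptyset$. By \textbf{M1}, each site is adjacent to at most $\Delta=C(d,N_0)\,r^d$ sites. A connected set can be traversed along a spanning tree, so a given site lies in at most $\Delta^{2n}$ connected sets of $n$ sites.

We now choose the parameters, in this order.
\begin{itemize}
\item Take $N=2d+1$ in Theorem \ref{key}. Choose $r$ so large that the number $\delta$ of Lemma \ref{shield} is less than $1/2$ and
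\begin{equation}\label{r}
C_N\Delta\,|\log\delta|^{-N}\le\frac1{16\Delta}.
\end{equation}
\item Choose $\eta\in(0,1)$ smaller than $\eta_0(n,\delta)$ for all $n\le\Delta$, and so small that
\begin{equation}\label{eta}
\frac{C_1}\eta\sum_{n\ge2}(4C_1\Delta^2\eta)^n\le\frac1{4\Delta}.
\end{equation}
\item Put $\tau=\eta/(16C_1\Delta)$.
\end{itemize}
These numbers depend only on $d$, $N_0$, $\lambda$ and $\rho$.

\begin{theorem}\label{pos}
Let $|p-\rho|\le\tau\kappa$. Then, for every admissible triple, $Z_\Lambda\ge0$ and
\begin{equation}\label{ind}
|Z_\Lambda-Z_{\Lambda\setminus\{j\}}|\le\frac1{2\Delta}\,Z_{\Lambda\setminus\{j\}},\qquad j\in\Lambda .
\end{equation}
\end{theorem}

\begin{proof}
We argue by induction on $|\Lambda|$, for all admissible triples at once. Clearly $Z_\emptyset\ge0$. It is enough to prove \eqref{ind}, because \eqref{ind} implies $Z_\Lambda\ge0$.

Write $p=\rho_\eta+e$. By \eqref{C1}, $|e|\le2C_1\eta\kappa$. Expand the product over $\Lambda$. The difference $Z_\Lambda-Z_{\Lambda\setminus\{j\}}$ consists of the terms in which $j$ carries the factor $e$. We group these terms according to the connected component $X$ of $j$ among the sites that carry $e$.

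Let $\Lambda_X$ be the set of sites of $\Lambda$ that are not adjacent to any site of $X$. Summation within a group restores the weight $p$ on $\Lambda_X$. Let $h_X$ be the function of $(v_k)_{k\in X^+}$ obtained by integrating $h$ against $p$ on $\Lambda_X$ and against $\rho_\eta$ on the rest of $Y\setminus X^+$. Then
\[
Z_\Lambda-Z_{\Lambda\setminus\{j\}}=\sum_XI_X,\qquad
I_X=\int h_X\;e^{\otimes X}\otimes\rho_\eta^{\otimes(X^+\setminus X)},
\]
where $X$ runs over the connected subsets of $\Lambda$ that contain $j$.

The sets $X^+$ and $(\Lambda_X)^+$ are disjoint. So we may freeze the variables in $X^+$ and apply the induction hypothesis to $\Lambda_X$. This shows that $h_X\ge0$, and hence $h_X\in\mathcal P_{|X^+|}$.

The set $\Lambda\setminus\{j\}$ is obtained from $\Lambda_X$ by adding at most $\Delta|X|$ sites. Using the induction hypothesis for each of them, we get
\begin{equation}\label{back}
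\int h_X\,\rho_\eta^{\otimes X^+}=Z_{\Lambda_X}\le\Big(1-\frac1{2\Delta}\Big)^{-\Delta|X|}Z_{\Lambda\setminus\{j\}}\le2^{|X|}Z_{\Lambda\setminus\{j\}} .
\end{equation}

\emph{Terms with $|X|\ge2$.} Apply \eqref{C1} in the variables of $X$:
\[
|I_X|\le(2C_1\eta)^{|X|}\,\frac{C_1}\eta\,Z_{\Lambda_X}.
\]
By \eqref{back} and \eqref{eta}, these terms add up to at most $Z_{\Lambda\setminus\{j\}}/(4\Delta)$.

\emph{The term $X=\{j\}$.} We claim that $h_X$ satisfies \eqref{S} in the variable $v_j$. Let $v,v'\in\mathbb K^{j^+}$ differ only at $j$. The operator $W=W_0+\sum_{k\in j^+}v_kU_k$ equals $W(v)$ on $Q_j$. Let $W^\zeta$ be given by Lemma \ref{shield}. For $|\zeta|<1/\delta$, the triple $(W^\zeta,Y\setminus j^+,\Lambda_X)$ is admissible. Its integral $Z(\zeta)$ is harmonic in $\zeta$, and it is non-negative by the induction hypothesis.

The variables in $Y\setminus j^+$ do not affect $Q_j$. So part (2) of Lemma \ref{shield} holds for all values of these variables, with the same $P$ and $T$. Thus $Z(0)=h_X(v)$ and $Z(1)=h_X(v')$. Harnack's inequality in the disc $|\zeta|<1/\delta$ gives
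\[
|Z(1)-Z(0)|\le\frac{2\delta}{1-\delta}\,Z(0)\le4\delta Z(0),
\]
which is the claim.

Now write $e=(\rho-\rho_\eta)+(p-\rho)$. We estimate the first part by Theorem \ref{key} and \eqref{r}, noting that $|j^+|\le\Delta$. We estimate the second part by \eqref{C1}. Together with \eqref{back}, this gives
\[
|I_{\{j\}}|\le\Big(\frac1{16\Delta}+\frac{\tau C_1}\eta\Big)Z_{\Lambda_X}=\frac{Z_{\Lambda_X}}{8\Delta}\le\frac{Z_{\Lambda\setminus\{j\}}}{4\Delta}.
\]
Adding the two estimates, we obtain \eqref{ind}.
\end{proof}

Suppose in addition that $\int p\,dt=1$. Theorem \ref{pos} remains true if $f$ is multiplied by any number of modulus one. Hence, for every admissible triple,
\begin{equation}\label{contr}
\Big|\int F\Big(W_0+\sum_{k\in Y}t_kU_k\Big)\prod_{k\in\Lambda}p(t_k)\prod_{k\in Y\setminus\Lambda}\rho_\eta(t_k)\,dt\Big|\le K .
\end{equation}
This bound does not depend on $\Lambda$, although the total variation of the measure may grow exponentially with $|\Lambda|$.

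\subsection{Proof of Theorem \ref{main}}

Near a point of $\C_+$, estimate \eqref{maineq} follows from Proposition \ref{ct}(2) with $W=\omega M$ and from Cauchy's formula. With $J=\diag(1,-1)$ we have $JAJ=-A$, and so $G(-\bar\omega)=-JG(\omega)^*J$. It is therefore enough to work near a point $\omega_0>0$. Direct multiplication shows that
\begin{equation}\label{z}
G(\omega)=\diag(1,\omega^{-1})\,\big(A-\diag(z\varepsilon,\mu)\big)^{-1}\diag(\omega,1),\qquad z=\omega^2 .
\end{equation}
We estimate the expectation of the middle factor. After replacing $g_k$ with $\omega_0^2g_k$, which preserves (R), we may assume that $z$ is close to $1$.

Put $m^*=m(1,0)$. Choose $y_0\in(0,1)$ and a rectangle
\[
\mathcal R=\{z:\ |\Re z-1|<\epsilon,\ 0<\Im z<\epsilon\},\qquad \epsilon<1/2,
\]
so that $m(1,y_0)$ and all $m(z,0)$, $z\in\mathcal R$, are within $\tau/12$ of $m^*$ in $\ell_1$. Below, $C$ and $c$ do not depend on $\alpha$, $\Lambda$, $x$, $x'$, $f$, $f'$, $v^0$ or $z$.

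\emph{Step 1: holomorphic dependence on the moments.} Let $\Lambda$ be a finite set of far sites, and let $Y=X_1\cup\Lambda^+$. Set $v=v^0$ on $X_0$ and $v_k=i$ outside $X_0\cup Y$. Define
\[
\Psi(v^0,m)=\int_{\R^Y}F(W(v))\prod_{k\in X_1\cup\Lambda}p_m(v_k)\prod_{k\in Y\setminus(X_1\cup\Lambda)}\rho_\eta(v_k)\,dv .
\]
This function is holomorphic in $v^0$. By \eqref{pair}, it is a continuous complex polynomial in $m\in\ell_1$. We claim that
\begin{equation}\label{ball}
|\Psi(v^0,m)|\le CK\qquad\text{if }\ \|m-m^*\|_{\ell_1}<\tau/2 .
\end{equation}

For such $m$ we have $|p_m-\rho|\le\tau\kappa$. Expand $p_m=\rho_\eta+e$ on $\Lambda$. Among the sites that carry $e$, let $X$ be the union of the connected components that contain a site adjacent to $X_1$. Group the terms according to $X$. Within a group, the weight $p_m$ is restored on the set $\Lambda'$ of sites of $\Lambda$ that are not adjacent to $X\cup X_1$. Freeze the variables in $X\cup X_1$ and apply \eqref{contr} to $\Lambda'$. Since $\|p_m\|_{L_1}\le2$, we get
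\[
|\Psi|\le K\,2^{|X_1|}\sum_X(2C_1\eta)^{|X|}
\le K\,2^{|X_1|}\Big(\sum_{n\ge0}(2C_1\Delta^2\eta)^n\Big)^{\Delta|X_1|}.
\]
The series converges by \eqref{eta}, and $|X_1|\le Cr^d$. This proves \eqref{ball}.

\emph{Step 2: spatial decay.} For $z\in\mathcal R$ and $t\in\C$, let
\[
m^t=(1-t)\,m(1,y_0)+t\,m(z,0).
\]
If $|t|\le2$, then $\|m^t-m^*\|_{\ell_1}\le5\tau/12$, so $|\Psi(v^0,m^t)|\le CK$.

Let $0\le t\le t_0$, with $t_0$ from Lemma A.2. By \eqref{sweep}, $\Psi(v^0,m^t)$ is the expectation of $F(W(v))$ over independent variables $v_k$. A site of $X_1\cup\Lambda$ has $v_k=zg_k$ with probability $t$, and we then call it a defect. Every other site outside $X_0$ has one of the values $g_k+iy_0$, $g_k+i\eta$, $i$.

Let $\Sigma$ consist of $x$, $x'$ and the positions of the defects, and put $S'=\{u:\dist(u,\Sigma)\ge5\}$. The unit neighborhoods of $S$ and $S'$ are disjoint. Apply Lemma \ref{rot} first to $S$, as in \eqref{K}, and then to $S'$, with $s=\min(y_0,\eta)$ and $L=b+2$. We obtain an absorbing multiplication operator $\widetilde W$ with
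\[
\Im\widetilde W\ge K^{-1}1_S+\beta'1_{S'},\qquad \beta'\ge c,
\]
whose resolvent differs from $R(W(v))$ by pointwise unitary factors.

Let $\ell$ be the distance function of Lemma A.2, and put $\varphi=\frac12\beta'\min(\ell,\ell(x))$. Then $2|\nabla\varphi|\le\beta'1_{S'}$. Also, $\varphi=0$ on $B(x',1)$ and $\varphi=\frac12\beta'\ell(x)$ on $B(x,1)$. Proposition \ref{ct}(2) gives
\[
|F(W(v))|\le2Ke^{-\beta'\ell(x)/2}.
\]
Taking the expectation and using Lemma A.2, we find that $|\Psi(v^0,m^t)|\le CKe^{-c|x-x'|}$ for $0\le t\le t_0$.

The two constants theorem in the domain $\{|t|<2\}\setminus[0,t_0]$ carries this bound to $t=1$, with a smaller $c$:
\begin{equation}\label{dec}
|\Psi(v^0,m(z,0))|\le CKe^{-c|x-x'|},\qquad z\in\mathcal R .
\end{equation}

\emph{Step 3: averaging over $X_0$.} Expand
\[
\Psi(v^0,m)=\sum_{\mathbf n}\Psi_{\mathbf n}(m)\prod_{k\in X_0}q(v^0_k)^{n_k},
\]
where $\mathbf n=(n_k)_{k\in X_0}$ runs over the multi-indices. Recall that $|X_0|\le2N_0\cdot C(d)$. We apply Cauchy's estimate on the circles $|q(v_k^0)|=1-1/(n_k+2)$. By \eqref{K}, \eqref{ball} and \eqref{dec},
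\begin{align}
|\Psi_{\mathbf n}(m)|&\le C\prod_k(n_k+2)^2,&&\|m-m^*\|_{\ell_1}<\tau/2,\label{c1}\\
|\Psi_{\mathbf n}(m(z,0))|&\le Ce^{-c|x-x'|}\prod_k(n_k+2)^2,&& z\in\mathcal R.\label{c2}
\end{align}
Now put $v_k^0=zg_k$ and take the expectation. With $m_0(z,0)=1$, we obtain the holomorphic function
\[
\mathcal F(z):=\E\,\Psi\big((zg_k)_{k\in X_0},m(z,0)\big)=\sum_{\mathbf n}\Psi_{\mathbf n}(m(z,0))\prod_{k\in X_0}m_{n_k}(z,0).
\]
By Cauchy's estimate in $m$, the Fr\'echet derivatives of $\Psi_{\mathbf n}$ at $m(z,0)$ also satisfy \eqref{c1}, with constants depending on their order. By Lemma A.1, the moments $m_n(z,0)$ and their derivatives decay faster than any power of $n$. Hence, on $\mathcal R$,
\[
|\mathcal F|\le Ce^{-c|x-x'|},\qquad |\mathcal F^{(l)}|\le C_l .
\]
On each horizontal segment of $\mathcal R$, the Landau--Kolmogorov inequality gives
\[
\|\mathcal F^{(l)}\|_\infty\le C_l\big(\|\mathcal F\|_\infty^{1/2}\|\mathcal F^{(2l)}\|_\infty^{1/2}+\|\mathcal F\|_\infty\big).
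\]
Consequently,
\begin{equation}\label{fin}
|\mathcal F^{(l)}(z)|\le C_l\,e^{-c|x-x'|/2},\qquad z\in\mathcal R,\ \ l\ge0 .
\end{equation}

\emph{Step 4: removal of the cutoffs.} By \eqref{sweep}, $\mathcal F(z)=\E F(W(v))$, where $v_k=zg_k$ on $X_0\cup X_1\cup\Lambda$ and the other $v_k$ are uniformly bounded. Let $\Lambda$ increase to the set of all far sites. Then $W(v)\to\diag(z\varepsilon,\mu)+i\alpha$ strongly. The resolvents are bounded by $1/\alpha$, so they converge strongly as well.

Next let $\alpha\to0$. For fixed $z\in\mathcal R$, \eqref{z} shows that $A-\diag(z\varepsilon,\mu)$ has an inverse with a non-random bound. Therefore $\mathcal F(z)$ tends to
\[
\E\big\langle f,(A-\diag(z\varepsilon,\mu))^{-1}f'\big\rangle .
\]
By Vitali's theorem, \eqref{fin} is preserved in both limits. Take the supremum over $f,f'$ and use \eqref{z}. This proves \eqref{maineq} for all $\omega\in\C_+$ near $\omega_0$.

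By Schur's test, every derivative of $\overline G$ is bounded in operator norm on this set. Hence $\overline G$ extends smoothly to the real axis near $\omega_0$, and \eqref{maineq} holds for the extension. Finally, we cover $\Omega$ by finitely many neighborhoods. Theorem \ref{main} is proved. \qed

\section{Evolution Equations}\label{s4}

The operator $\mathcal A=M^{-1}A$ is self-adjoint for the energy inner product $\langle\cdot,M\cdot\rangle$. For a non-random $f\in\mathcal H$, the solution of \eqref{wave} with $Mu(0)=f$ is
\[
u(t)=e^{-it\mathcal A}M^{-1}f .
\]
For Maxwell's equations, this means that the electric displacement and the magnetic induction are prescribed at $t=0$. The energy is conserved, so $\|u(t)\|\ge c\|f\|$ for all $t$ and for every realization of the medium. The mean behaves differently.

\begin{theorem}\label{time}
Assume \textbf{M1} and \textbf{M2}.
\begin{enumerate}
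\item For every $\chi\in C_0^\infty(\R\setminus\{0\})$ and every $N$, there is a number $C$ such that
\[
\|\E\,\chi(\mathcal A)u(t)\|\le C(1+|t|)^{-N}\|f\|,\qquad f\in\mathcal H,\ t\in\R .
\]
\item If $f$ is orthogonal to $\ker A$, then $\|\E\,u(t)\|\to0$ as $|t|\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $G(\omega)=(\mathcal A-\omega)^{-1}M^{-1}$ and $G(\bar\omega)=G(\omega)^*$. By Stone's formula,
\[
\chi(\mathcal A)e^{-it\mathcal A}M^{-1}=\lim_{y\downarrow0}\frac1\pi\int\chi(\omega)e^{-it\omega}\,\Im G(\omega+iy)\,d\omega .
\]
The convergence is in norm and is uniform over realizations, because the Poisson integral of $\chi(\omega)e^{-it\omega}$ converges uniformly. Take the expectation. By Theorem \ref{main}, the right-hand side becomes the Fourier transform of the function $\pi^{-1}\chi(\omega)\Im\overline G(\omega+i0)$, which is smooth in operator norm and has compact support. It remains to integrate by parts $N$ times.

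(2) The vector $M^{-1}f$ is orthogonal to $\ker\mathcal A=\ker A$ in the energy inner product. Choose $\chi_n\in C_0^\infty(\R\setminus\{0\})$ with $0\le\chi_n\le1$ and $\chi_n\to1$ on $\R\setminus\{0\}$. By conservation of energy and dominated convergence,
\[
\sup_t\E\|(1-\chi_n(\mathcal A))u(t)\|\le C\,\E\|(1-\chi_n(\mathcal A))M^{-1}f\|\to0 .
\]
Now apply (1) to each $\chi_n$.
\end{proof}

\section{Polycrystals and the Effective Medium}\label{s5}

\subsection{Maxwell and acoustic equations}

Partition $\R^d$ into measurable cells of uniformly bounded diameter, so that the number of cells meeting a unit ball is uniformly bounded. Let $\varepsilon=g_k\varepsilon_k$ on the $k$-th cell. Here the $\varepsilon_k$ are non-random positive-definite matrices, uniformly bounded together with their inverses, and the $g_k$ are as in \textbf{M2}. After a change of the unit of length, \textbf{M1} holds with $\mu=1$. The cells need no regularity.

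\begin{theorem}
For such a medium, the following statements hold.
\begin{enumerate}
\item Let $d=3$. The operator $\E(\curl\curl-\omega^2\varepsilon)^{-1}$ extends smoothly to $\omega\in\R\setminus\{0\}$ and satisfies \eqref{maineq}. If $(E,H)$ solves Maxwell's equations, and $\varepsilon E(0)$ and $H(0)$ are non-random divergence-free fields in $L_2$, then
\[
\|\E E(t)\|_{L_2}+\|\E H(t)\|_{L_2}\to0,\qquad t\to\infty .
\]
\item Let $d\ge1$. The operator $\E(-\dv\varepsilon^{-1}\nabla-\omega^2)^{-1}$ extends smoothly to $\omega\in\R\setminus\{0\}$ and satisfies \eqref{maineq}. If $\partial_t^2w=\dv(\varepsilon^{-1}\nabla w)$, with non-random $w(0)\in L_2$ and $\partial_tw(0)=0$, then $\|\E w(t)\|_{L_2}\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\mu=1$, the diagonal blocks of $G(\omega)$ are
\[
\omega(D^*D-\omega^2\varepsilon)^{-1}\qquad\text{and}\qquad\omega(D\varepsilon^{-1}D^*-\omega^2)^{-1}.
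\]
In case (1), take $D=-i\curl$. Then $(\ker A)^\perp$ consists of the pairs of divergence-free fields. In case (2), take $D=-i\dv$. Then $f=(0,w(0))$ is orthogonal to $\ker A$, and $w$ is the second component of $u$. Now apply Theorems \ref{main} and \ref{time}.
\end{proof}

\subsection{Effective wave numbers}

The constants in Theorem \ref{main} depend on the geometry only through $N_0$ and $\lambda$. So we may let $(x_k,U_k,\mu)$ be random and independent of $(g_k)$, provided \textbf{M1} holds with non-random $N_0$ and $\lambda$. Theorems \ref{main} and \ref{time} remain true by conditioning. In this way we obtain media whose law is invariant under all translations, such as a checkerboard with a uniformly distributed shift.

For such a medium, $\overline G(\omega)$ is a Fourier multiplier with a matrix symbol $\widehat G(\xi,\omega)$. The singularities of the symbol in $\xi$ are the effective wave numbers of the theory of multiple scattering.

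\begin{theorem}
Assume that the law of $M$ is translation invariant, and let $\Omega$ and $\gamma$ be as in Theorem \ref{main}. For $\omega\in\Omega$, the symbol $\widehat G(\xi,\omega)$ and all its derivatives in $\omega$ are holomorphic in the tube $|\Im\xi|<\gamma$. In particular, there is no real effective wave number at any non-zero real frequency.
\end{theorem}

\begin{proof}
Let $\phi\in C_0^\infty(\R^d)$, and let $e$ be a constant vector. By \eqref{maineq}, the Fourier transform of $\partial_\omega^{\,l}\overline G(\omega)(\phi e)$ is holomorphic in the tube. For real $\xi$ it equals $\widehat\phi(\xi)\,\partial_\omega^{\,l}\widehat G(\xi,\omega)e$. Given a bounded part of the tube, choose $\phi$ close enough to the delta function that $\widehat\phi$ has no zeros there, and divide by $\widehat\phi$.
\end{proof}

\section*{Appendix}

\textsc{Decay of the moments.}

\smallskip
\textbf{Lemma A.1.} \emph{For every $N$, the moments $m_n(z,y)$ in \eqref{mom} and all their derivatives in $(z,y)$ are $O(n^{-N})$, uniformly on compact subsets of $(\overline\C_+\setminus\{0\})\times[0,\infty)$.}

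\begin{proof}
For $t\in I$, the point $v=zt+iy$ lies in $\overline\C_+$, so $|q(v)|\le1$ and $|v+i|\ge1$. Moreover,
\[
q(v)^n=\frac{(v+i)^2}{2iz\,(n+1)}\,\partial_t\,q(v)^{n+1}.
\]
Integrating by parts $N'$ times, we get
\[
m_n(z,y)=\frac{n!}{(n+N')!}\int_I q(zt+iy)^{n+N'}a_{N'}(t,z,y)\,dt,
\]
where $a_{N'}$ is smooth and does not depend on $n$. A derivative of order $l$ in $(z,y)$ produces a factor $O(n^l)$. Take $N'=N+l$.
\end{proof}

\textsc{Paths among rare defects.}

\smallskip
\textbf{Lemma A.2.} \emph{There is a $t_0\in(0,1)$, depending only on $d$ and $N_0$, with the following property. Let the sites be declared defects independently, each with probability at most $t_0$. Let $\Sigma$ consist of two given points $x,x'$ and the positions of the defects. Put}
\[
\ell(u)=\inf\int\min\big(1,(\dist(\cdot,\Sigma)-5)_+\big)\,ds,
\]
\emph{where the infimum is over rectifiable paths from $x'$ to $u$. Then, with $n=\lfloor|x-x'|/16\rfloor$,}
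\[
\mathbb P\big(\ell(x)<n/4-1\big)\le e^{-n}.
\]

\begin{proof}
This is a Peierls argument. Take a path from $x'$ to $x$. Put $u_0=x'$, and for $i<n$ let $u_{i+1}$ be the last point of the path at distance $16$ from $u_i$. This point exists because $|x-u_i|\ge16$. The points $u_0,\ldots,u_n$ are at mutual distances at least $16$.

Round each $u_i$, by a fixed rule, to a point $\tilde u_i\in d^{-1/2}\mathbb Z^d$ with $|u_i-\tilde u_i|\le1/2$. The rounded sequence starts at a fixed point, has steps of length at most $17$, and has mutual distances at least $15$. There are at most $C^n$ such sequences.

Call $\tilde u_i$ bad if there is a defect within distance $7$ of it. For a fixed sequence these events are independent, and each has probability at most $Ct_0$. So the probability that some sequence has at least $n/2$ bad points among $\tilde u_1,\ldots,\tilde u_n$ is at most $(2C)^n(Ct_0)^{n/2}$. This is at most $e^{-n}$ if $t_0$ is small.

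Outside this event, every path has at least $n/2-2$ indices $i\ge1$ with $\dist(\tilde u_i,\Sigma)>7$. For each of them, the integrand equals $1$ on $B(u_i,1/2)$, and the path has length at least $1/2$ in that ball. These balls are disjoint, so $\ell(x)\ge n/4-1$.
\end{proof}

\end{document}
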